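\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{criterion}{Criterion $\bigstar$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\rate}{\operatorname{rate}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fh}{\mathfrak h}
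\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}
\title[Linearizable polynomials in characteristic $p$]{Classification of linearizable polynomials over complete non-Archimedean fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Linearizability, small divisors, positive characteristic}

\begin{abstract}
Over a complete non-Archimedean field of characteristic $p$, Herman conjectured that small divisors usually prevent linearization. Lindahl conjectured that the only polynomials that overcome them are those with constant derivative, and Ren confirmed this for three families.

In this paper, we solve the problem for all polynomials. A polynomial is linearizable at a periodic point with small divisors if and only if it is a quotient, by a finite group of roots of unity, of a polynomial with constant derivative. In particular, no polynomial of degree prime to $p$ is linearizable at such a point, and Lindahl's conjecture holds in degree $d$ exactly when $p\nmid d$ or $d=2$.
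\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A convergent power series $f(z)=\lambda z+\cdots$ over a complete valued field is \emph{linearizable} if $h\circ f=\lambda h$ for some convergent series $h(z)=z+\cdots$. A polynomial is linearizable at a periodic point if its first return map is. When $\lambda$ is neither $0$ nor a root of unity, there is a unique formal solution $h$, which is the same for all iterates of $f$. The question is whether it converges.

Over $\CC$, Siegel \cite{Sie42} and Brjuno \cite{Brj71} proved convergence under arithmetic conditions on $\lambda$, and Yoccoz \cite{Yoc95} showed that Brjuno's condition is necessary for quadratic polynomials. Herman and Yoccoz \cite{HY83} showed that $h$ always converges over a non-Archimedean field of characteristic $0$. In characteristic $p$ the identity $\lambda^{p^n}-1=(\lambda-1)^{p^n}$ violates Brjuno's condition as soon as $|\lambda-1|<1$, and Herman \cite{Her87} conjectured that divergence is then the rule.

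\begin{notation}
We fix a complete non-Archimedean field $\cK$ of characteristic $p>0$. We may and do assume it algebraically closed. A periodic point has \emph{small divisors} if its multiplier $\lambda$ is not a root of unity and $|1-\lambda^n|<1$ for some $n\ge1$.
\end{notation}

For every other multiplier the answer is known \cite{HY83,Lin04}. With small divisors, Lindahl \cite{Lin04,Lin10} proved divergence for $\lambda z+az^2$ ($p$ odd) and for $\lambda z+az^{p+1}$, where $a\ne0$ and $|1-\lambda|<1$. He also found a family where the small divisors cancel.

\begin{theorem}[\cite{Lin10}, Theorem 3]\label{t:Lindahl}
If $|\lambda|=1$ and $\lambda$ is not a root of unity, then every convergent series $\lambda z+\sum_{p\mid i}a_iz^i$ fixing $0$ is linearizable.
\end{theorem}

\begin{conjecture}[\cite{Lin04}, Conjecture 2.2]\label{c:Lindahl}
Let $f(z)=\lambda z+\cdots\in\cK[z]$ with $0<|1-\lambda|<1$. Then $f$ is linearizable if and only if $f'$ is constant.
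\end{conjecture}

Ren \cite{Ren20} gave a sufficient condition for divergence in terms of the coefficients of $h$. He used it to prove the conjecture for binomials and, when $p\ge5$, for the family $\lambda z+az^2+bz^p$ and for some cubic polynomials. We treat all polynomials. The answer involves a larger family than the one in the conjecture.

\begin{definition}
A polynomial of degree at least $2$ is \emph{exceptional} if it is affinely conjugate to
\begin{equation}\label{e:exc}
zQ(z)^m,\qquad Q(z)=c+\sum_{p\,\mid\, mi+1}c_iz^i,\qquad c\neq0,\quad p\nmid m .
\end{equation}
\end{definition}

The polynomial $g(w)=wQ(w^m)$ has constant derivative $c$, and \eqref{e:exc} is its quotient under $z=w^m$. For $m=1$ we recover Lindahl's family. For additive $g$ we get the subadditive polynomials considered in \cite{Bri16}.

\begin{theorem}\label{t:main}
Let $f\in\cK[z]$ have degree at least $2$, and let $z_0$ be a periodic point with small divisors. Then $f$ is linearizable at $z_0$ if and only if $f$ is exceptional.
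\end{theorem}

So linearizability is an algebraic property of $f$. It depends neither on the periodic point nor on the absolute value that produces the small divisors.

\begin{theorem}\label{t:app}
Let $d\ge2$.
\begin{enumerate}
\item If $p\nmid d$, no polynomial of degree $d$ is linearizable at a periodic point with small divisors.
\item Conjecture~\ref{c:Lindahl} holds in degree $d$ if and only if $p\nmid d$ or $d=2$.
\end{enumerate}
\end{theorem}

Part (1) covers all cubic polynomials for $p\neq3$, as expected in \cite{Ren20}. It also proves the conjecture in \cite{Lin10} on $\lambda z+az^{p+1}$.

The proof has a local and a global part. Locally, linearizability forces the multipliers of infinitely many cycles to be $p$-adic powers of $\lambda$ (Criterion~$\bigstar$). The mechanism, in which a loss at one power of $p$ is inherited by the next, is that of Ren's dominance property. Globally, we specialize $f$ to a function field. There, the sum of $\log|f'|$ along each of these cycles is the same for all its Galois conjugates. Computing the mean of this sum shows that $f$ is post-critically finite. This is far from enough, since such polynomials form infinitely many families of dimension $\lfloor d/p\rfloor$ when $d>2$ \cite{Ing26}. The main step is to show that the sum must fluctuate unless $f$ is exceptional. For cycles of length $N$, this requires equidistribution of pairs of points with error $o(1/N)$. We obtain it from a bound of Manin--Mumford type with exponent arbitrarily close to $2$ (Proposition~\ref{p:count}).

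Several ideas come from characteristic $0$. The use of the fluctuations of $\log|f'|$ to detect special maps is due to Zdunik \cite{Zdu90}. Homoclinic orbits were used to study multipliers by Ji and Xie \cite{JX23}. Rigidity of local symmetries of Julia sets goes back to Levin \cite{Lev90}; see \cite{JY26} for non-Archimedean rigidity in uniform Manin--Mumford problems. Our equidistribution lemmas are variants of the methods of Favre--Rivera-Letelier \cite{FRL06} and Yuan \cite{Yua08}. We do not treat rational maps.

\section{Preliminaries}

\subsection{Exceptional polynomials}

\begin{lemma}\label{l:exc}
Let $f$ have degree $d\ge2$ and $f'\ne0$. Then $f$ is exceptional if and only if $p\mid d$ and there is an effective $\mathbb R$-divisor $E$ on $\mathbb A^1$ with $f^*E-E=\dv f'$. An iterate of $f$ is exceptional if and only if $f$ is.
\end{lemma}

\begin{proof}
For \eqref{e:exc} we have $f'=cQ^{m-1}$, and we take $E=(1-1/m)[0]$.

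Conversely, $\deg E=\deg f'/(d-1)<1$. If $E=0$, then $f'$ is constant and we move a fixed point to $0$. Otherwise let $b$ have coefficient $e>0$ in $E$. Its backward orbit is infinite, because a totally ramified finite point would give $f'=0$. So $f^k(z)=b$ for some $k$ and some $z$ outside the support of $E$. If $m$ is the local degree of $f^k$ at $z$, then $\ord_z(f^k)'=me<m$. Hence $p\nmid m$ and $e=1-1/m\ge1/2$. It follows that $E=e[b]$, and we take $b=0$. The equation now shows that $0$ is a simple zero of $f$ and that all other zeros have multiplicity $m$. Thus $f=zQ^m$ and $f'=cQ^{m-1}$. This says $Q+mzQ'=c$, which is \eqref{e:exc}.

Finally, $f^*$ multiplies the $\ell^1$-norm of divisors by $d$. So each iterate of $E\mapsto f^*E-\dv f'$ has at most one fixed point, which is then fixed by the map itself.
\end{proof}

\subsection{Dynamics over a function field}

In the rest of this section, $F$ is the function field of a curve over an algebraically closed field $k$, and $f\in F[z]$ is monic of degree $d\ge2$ with $f'\ne0$. We write $\Per$ for the set of periodic points separable over $F$. The letter $C$ denotes positive constants depending only on fixed data. The \emph{degree} of a polynomial in two variables is the larger of its two partial degrees.

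For each place $w$, put $|\cdot|_w=e^{-\ord_w}$ and embed $\overline F$ in $\CC_w$. The letter $\sigma$ denotes a Haar-random element of $\operatorname{Aut}(\overline F/F)$. The product formula reads $\sum_w\EE\log|\sigma\alpha|_w=0$ for $\alpha\in\overline F^\times$.

\begin{notation}
Let $S$ be a finite set of places outside which $f$ has integral coefficients and integral critical points. For $w\in S$, fix $R>1$ in $|F|_w$ such that $|f(z)|=|z|^d$ and $f'(z)\neq0$ for $|z|\ge R^{1/d}$. For $w\notin S$, put $R=1$. We usually omit $w$ from the notation.
\begin{enumerate}
\item $K$, $G$ and $\mu$ are the Berkovich filled Julia set, the Green function and the equilibrium measure of $f$; see \cite{BR10}. We put $L=\int\log|f'|\,d\mu$.
\item $\cD_j=\{|f^j|\le R\}$. Its components are the \emph{discs of level $j$}. At their boundary points $G$ equals $g_j=d^{-j}\log R$.
\item For $z\in K$, $D_j(z)$ is the disc of level $j$ containing $z$. Its radius is $r_j(z)$, the degree of $f^j$ on it is $m_j(z)$, and $\rho_j=\log(R/r_j)$.
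\end{enumerate}
\end{notation}

The measure $\mu$ is ergodic and $G(z)=\int\log|z-\cdot|\,d\mu$. We have $\mu(D_j)=m_jd^{-j}$, and $f^j$ sends the normalized restriction of $\mu$ to $D_j$ onto $\mu$. For $z\in K$, the value of $G$ at the boundary point of $D(z,r)$ is $\int_0^r\mu(D(z,s))\,ds/s$. Hence, for $w\in S$,
\begin{equation}\label{e:modulus}
\rho_{j+1}-\rho_j\ge 1/(Cm_j).
\end{equation}
The Schwarz lemma gives
\begin{equation}\label{e:subadd}
\log|(f^j)'|\le\rho_{j+i}-\rho_i\circ f^j\le\rho_j,\qquad m_{j+i}\le m_j\cdot m_i\circ f^j .
\end{equation}
In particular $\rho_j\le Cj$. So $G\le Cr^{1/C}$ within distance $r$ of $K$, and $\log|z-c|\in L^2(\mu)$ for every $c$.

We call $w$ \emph{expanding} if $\rho_j\to\infty$ almost everywhere. By \eqref{e:subadd}, this holds when $L>0$.

\begin{lemma}\label{l:Kingman}
If $w$ is expanding, then $\rho_j/j\to L$ and $(\log m_j)/j\to0$ in $L^1(\mu)$. Otherwise $\rho_j$ is bounded at almost every point, and $\rho_j/j\to0$ in $L^1(\mu)$.
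\end{lemma}

\begin{proof}
The set where $\rho_j\to\infty$ is invariant, so ergodicity gives the second statement. If $w$ is expanding, almost every point is classical and non-critical. At such a point $\rho_{j+1}-\rho_j\circ f$ decreases to $\log|f'|$, and $m_{j+1}/m_j\circ f$ decreases to $1$. Integrate and apply the subadditive ergodic theorem.
\end{proof}

\subsection{Equidistribution on a curve}

We use the Hodge index theorem in the following form: an integrable adelic divisor of degree $0$ on a curve over $\overline F$ has non-positive self-intersection (see \cite{Car18}).

Let $Z$ be a smooth projective curve over $\overline F$ with non-constant functions $x,y$. Let $T$ be a set of $M$ points at which $x$ is finite and $y$ is preperiodic. For each $w$ and $\sigma$, we work on the Berkovich curve of $\sigma Z$ over $\CC_w$ and suppress $\sigma$. Put $\nu_y=y^*\mu/\deg y$, and let $\cE$ denote Dirichlet energy.

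\begin{lemma}\label{l:Hodge}
Suppose that at each place of a finite extension of $F$ we are given open discs $B_P\ni P$ $(P\in T)$, equal to residue discs at almost all places. Suppose that $x$ maps $B_P$ isomorphically onto a disc of radius $r_P$. Suppose also that on $B_P$ we have $G\circ y\le1/M$ above $S$, and $G\circ y=0$ elsewhere. Put $\Lambda=M^{-1}\sum_P\sum_w\EE\log(1/r_P)$.

Fix $w$. Let $\varphi$ be a piecewise linear function, constant on each $B_P$ and depending on $\sigma$ in a locally constant way. Then
\[
\Big|\EE\Big(\frac1M\sum_{P\in T}\varphi(P)-\int\varphi\,d\nu_y\Big)\Big|^2\le\frac{\Lambda+2|S|}{M}\,\EE\,\cE(\varphi).
\]
\end{lemma}

\begin{proof}
Averaging over a decomposition group preserves the left side and does not increase the energy. So we may regard $\varphi$ as a vertical adelic divisor. Give $P$ the Green function equal to $\log(r_P/|x-x(P)|)$ on $B_P$ and to $0$ elsewhere. Then $\overline P{}^2=\sum_w\EE\log r_P$, and $\overline P\cdot\overline{P'}\ge0$ for $P\ne P'$. So $\overline T=\sum\overline P$ satisfies $\overline T{}^2\ge-M\Lambda$.

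Let $\overline Y$ be the pullback by $y$ of the canonical adelic divisor of $f$, divided by $\deg y$. Then $\overline Y{}^2=0$ and
\[
\overline T\cdot\overline Y=\sum_P\sum_w\EE\, G(y(\partial B_P))/\deg y\le|S| .
\]
Let $I$ be the expectation to be bounded. Expanding $(\overline T/M-\overline Y+s\varphi)^2\le0$ gives $2sI-s^2\EE\,\cE(\varphi)\le(\Lambda+2|S|)/M$ for all $s$.
\end{proof}

Take $Z=\mathbb P^1$, and let $T$ be the Galois orbit of some $y\in\Per$. Take $r_P=\min(r,(2M)^{-C})$ on $S$ and $r_P=1$ elsewhere. For $w\in S$, $|c|\le R$ and $0<r\le R$, we get
\begin{equation}\label{e:1D}
\Big|\EE\log\max(|\sigma y-c|,r)-\int\log\max(|z-c|,r)\,d\mu\Big|\le\frac{C\log(2MR/r)}{\sqrt M}.
\end{equation}

\subsection{Auxiliary polynomials}

Let $\delta=d^n$, and let $V$ be the space of polynomials in $x,y$ of degree less than $\delta$. For $i=\sum i_sd^s<\delta$ written in base $d$, put $e_i=\prod_s(f^s)^{i_s}$. The products $e_i(x)e_j(y)$ form a basis of $V$ with determinant $1$. On $\cD_n^2$ they are bounded by $R^{2dn}$.

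Fix $w\in S$ and $b\in F$ with $|b|=R$. We call $f^{-n}(b)^2$, counted with multiplicities, the \emph{grid}.

\begin{lemma}\label{l:basis}
Let $\Phi$ be a function on $\cD_n^2$ with $|\Phi|\le\kappa$ and with mean $\overline\Phi$ on the grid. Let $\Theta\in\CC_w[x,y]$ have degree at most $\kappa$. Suppose that $\log|\Theta|\le\Phi$ on $\cD_n^2$, with equality on the grid. Then $V$ has a basis $(H_{ij})$ such that
\[
\log|H_{ij}|\le\Phi+Cn\ \text{ on }\cD_n^2,\qquad \log|\det(H_{ij})|\ge\delta^2\overline\Phi-C\kappa^2\delta .
\]
It is defined over $F_w$ if $\Theta$ is.
\end{lemma}

\begin{proof}
Identify $V$ with $\CC_w[x,y]/(f^n(x)-b,f^n(y)-b)$. Multiplication by $\Theta$ has determinant of absolute value $\exp(\delta^2\overline\Phi)$. If $i,j<\delta-\kappa$, we take $H_{ij}=\Theta e_ie_j$.

The leading coefficient of a polynomial is bounded by its supremum on $K$. So multiplication by $x$ or $y$ has norm at most $R$ for the supremum norm on $\cD_n^2$. Also, $|\Theta|\le e^{C\kappa}$ on $\cD_0^2$. Hence multiplication by $\Theta$ has norm at most $e^{C\kappa}$. For the remaining indices, at most $2\kappa\delta$ in number, we take the class of $\Theta e_ie_j$ times a scalar of size $e^{-C\kappa}$.
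\end{proof}

To build $\Theta$ we approximate indicator functions. Let $A$ be a disc of level $\ell$. Let $\iota_A$ be $(f^\ell)^q$ times the sum of the principal parts of $(f^\ell)^{-q}$ at its poles in $A$. This is a polynomial of degree less than $qd^\ell$, defined over $F_w$ if $A$ has a center in $F$. Laurent expansion on circles just outside $A$ gives $|\iota_A-1_A|\le|f^\ell|^q/R^q$. Thus
\begin{equation}\label{e:idem}
|\iota_A-1_A|\le R^{-q/2}\quad\text{on }\cD_{\ell+1}.
\end{equation}

\begin{definition}
A pair $(x,y)\in\Per^2$ is \emph{$\ell$-uniform} if, for all $w\in S$ and all discs $A,A'$ of level $\ell$,
\[
|\Prob(\sigma x\in A,\ \sigma y\in A')-\mu(A)\mu(A')|\le d^{-4\ell}.
\]
\end{definition}

\begin{lemma}\label{l:uniform}
For large $\ell$, the pairs that are not $\ell$-uniform are zeros of a nonzero $H\in F[x,y]$ of degree at most $d^{15\ell}$ and height at most $Cd^{45\ell}$.
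\end{lemma}

\begin{proof}
Put $s=d^{5\ell}$, $n=12\ell$ and $\Phi=\pm s1_{A\times A'}$. Let $\Theta=1+(\gamma-1)\iota_A(x)\iota_{A'}(y)$, where $|\gamma|=e^{\pm s}$ and $q=Cs$. Lemma~\ref{l:basis} applies with $\kappa=Cd^{6\ell}$.

Suppose that $\delta^2$ pairs $P_i$ impose independent conditions on $V$. The product formula for their evaluation determinant gives $\sum_i\EE\Phi(\sigma P_i)\ge\delta^2(\overline\Phi-C\ell)$. So the pairs with $\EE\Phi<\overline\Phi-C\ell$ lie on a curve of degree less than $\delta$. Take the union over $w$, $A$, $A'$ and the sign.

The set of non-uniform pairs is Galois-stable and separable over $F$. Cramer's rule therefore gives an equation over $F$ whose coefficients are proportional to minors of a matrix of monomials in periodic points. These minors have size $O(d^{30\ell})$ and entries bounded by $R^{2d^{15\ell}}$ at each place. This bounds the height.
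\end{proof}

\begin{notation}
Write $f'=a\prod_c(z-c)$. If the critical points are preperiodic, put
\[
\psi(z)=\sum_c\log|z-c|,\qquad\psi_n(z)=\sum_c\log\max(|z-c|,r_n(c)).
\]
For $H\in\overline F[x,y]$ and $(x,y)\in\Per^2$, put
\[
\fh_n(H;x,y)=\sum_w\EE\log\sup\{|\sigma H|_w\text{ on }D_n(\sigma x)\times D_n(\sigma y)\}.
\]
\end{notation}

This quantity is additive in $H$. By the product formula, it can be negative only if $H(x,y)=0$.

\begin{lemma}\label{l:sharp}
Assume that the critical points are preperiodic. Fix $w\in S$. Let $A$ be a disc of level $\ell$ with a center in $F$, or the union of the other discs of that level. For each $n>\ell$ there is a nonzero $H\in F[x,y]$ of degree less than $\delta=d^n$ such that, on $\Per^2$,
\[
\fh_n(H;x,y)\le\lceil\sqrt\delta\,\rceil\,\EE[1_A(\sigma x)\psi_n(\sigma y)]+Cn^2 .
\]
Here $C$ may depend on $\ell$.
\end{lemma}

\begin{proof}
Let $s=\lceil\sqrt\delta\,\rceil$ and $\Phi=s1_A(x)\psi_n(y)$, so that $|\Phi|\le Csn$. Use \eqref{e:idem} with $q$ a large multiple of $sn$ to approximate $1_A$ by $\iota\in F_w[x]$. Put
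\[
\Theta=\iota(x)\,(f'(y)/a)^s+1-\iota(x).
\]
On the grid we have $|y-c|\ge r_n(c)$, so $\log|\Theta|=\Phi$ there. Also $\overline\Phi\ge0$, because the mean of $\log|y-c|$ is $d^{-n}\log|f^n(c)-b|=g_n$.

Apply Lemma~\ref{l:basis} with $\kappa=Csn$. Take the lattice spanned by the $H_{ij}$, dilated by $e^{Cn^2}$, at $w$. Take the lattices spanned by the $e_ie_j$ at the other places. For $C$ large, they define a vector bundle on the base curve of slope greater than its genus. Riemann--Roch gives a nonzero section $H$.
\end{proof}

\section{Non-linearizability criterion}

In \S\ref{s:state} we state the criterion and the ``rigidity'' property, which is proved in \S\ref{s:rigid}. The criterion is proved in \S\ref{s:crit}. Theorem~\ref{t:main} is deduced from the two in \S\ref{s:main}.

\subsection{The criterion and the rigidity property}\label{s:state}

\begin{notation}
From now on $N$ denotes a power of $p$. Let $f(z)=\lambda z+\cdots$ be a polynomial with $0<|\lambda-1|<1$. Put $t=\lambda-1$, and let $v$ be the valuation with $v(t)=1$ and valuation ring $\cO$. Put
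\[
U_s=\{v(z)>s\},\qquad v_s\Big(\sum c_iz^i\Big)=\inf_i\,(v(c_i)+is).
\]
We call $f$ \emph{normalized} if $f\in\cO[z]$ and its reduction has degree at least $2$. This can be arranged by scaling $z$.
\end{notation}

A normalized $f$ is an automorphism of each $U_s$ with $s\ge0$. The series $\Phi_N=f^N-z$ tend to $0$ on $U_0$, so all periods in $U_0$ are powers of $p$.

\begin{criterion}
Let $f$ be normalized. If some point of $U_0$ of period $N$ has a multiplier that is not of the form $\lambda^{N\beta}$ with $\beta\in\ZZ_p^\times$, then $f$ is non-linearizable.
\end{criterion}

\begin{proposition}[Rigidity property]\label{p:rigid}
Let $F$ be the function field of a curve over an algebraically closed field of characteristic $p$, and let $f\in F[z]$ be normalized at a place $v$. Suppose that for every $N$ and every fixed point $x\in U_0$ of $f^N$:
\begin{itemize}
\item[(M1)] a positive power of $(f^N)'(x)$ lies in a fixed finitely generated subgroup of $F^\times$;
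\item[(M2)] $v((f^N)'(x)-1)\le N$.
\end{itemize}
Then $f$ is exceptional.
\end{proposition}

\subsection{Proof of the criterion}\label{s:crit}

Assume that $h$ converges, and choose $s_0>0$ such that $h$ is an automorphism of $U_{s_0/2}$. Put $X=h/h'$ and $\partial=X\,d/dz$. Then $\partial^p=\partial$, and $\partial$ commutes with composition by $f$.

For a sequence of series $(\varphi_N)$, put $\rate_s(\varphi_N)=\liminf v_s(\varphi_N)/N$. This is a concave, non-decreasing function of $s$. If $\rate_s(\varphi_{pN}-\varphi_N)>0$, then $\varphi_N$ converges for $v_s$. Consider the condition
\begin{itemize}
\item[$\mathrm H(a)$:] $X$ converges on $U_a$, and $\rate_s(\Phi_N-t^NX)>1$ for all $s>a$.
\end{itemize}
Since $f^N=h^{-1}((1+t^N)h)$, condition $\mathrm H(s_0/2)$ holds.

Assume $\mathrm H(a')$, and fix $a$ with $a'<a\le s_0$. Then $X$ has a finite set $\mathcal X$ of zeros in $U_a$, permuted by $f$. By Taylor's formula, there is $\eta>0$ such that for all $b\ge a$ and all $\varphi$ analytic on $U_b$,
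\begin{equation}\label{e:Taylor}
\rate_s(\varphi\circ f^N-\varphi-t^N\partial\varphi)\ge1+\eta\qquad(s>b).
\end{equation}

Let $a\le b\le s_0$. We call $u\in1+z\cK[\![z]\!]$ \emph{$b$-admissible} if $u$ is a unit on $U_{s_0}$ and $u\circ f/u$ is a unit on $U_b$. For such $u$, put
\[
[u]_N=u\circ f^N/u,\qquad\phi=\partial u/u,\qquad V_u(s)=\min\{1,\rate_s([u]_N-1)\}.
\]
The function $V_u\colon(b,\infty)\to[0,1]$ is concave and equals $1$ for $s>s_0$. Let $s(u)\in[b,s_0]$ be the infimum of $\{V_u=1\}$. For $s>s_0$ we have $([u]_N-1)/t^N=\phi+O(t^N)$. By concavity, the successive differences of this sequence have positive rate for all $s>s(u)$. Hence $\phi$ converges on $U_{s(u)}$.

\begin{lemma}\label{l:peel}
Suppose that $u$ is $b$-admissible and $\phi$ converges on $U_b$. Then $u=u_0u_1^p$, where $u_0,u_1$ are $b$-admissible and $u_0$ is analytic on $U_b$, with an $f$-invariant divisor supported in $\mathcal X$.
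\end{lemma}

\begin{proof}
The function $\omega=u'/u=\phi/X$ is meromorphic on $U_b$. As a logarithmic derivative, it satisfies $\omega^{(p-1)}+\omega^p=0$. So its poles are simple, with residues in $\FF_p$. The residues are constant along cycles, because $f'\cdot\omega\circ f-\omega$ is analytic.

Subtract the logarithmic derivative of a polynomial $\prod(1-z/x)^{n_x}$ with $0\le n_x<p$. We are left with an analytic function $\sum_{i\ge1}c_iz^{i-1}$ satisfying $c_{pi}=c_i^p$. Its convergence forces $v(c_i)+ib\ge0$. It is therefore the logarithmic derivative of the unit $\prod_{p\nmid i}\mathrm{AH}(c_iz^i/i)$, where $\mathrm{AH}$ is the Artin--Hasse series. Let $u_0$ be the product of the polynomial and this unit. Then $u/u_0$ has derivative $0$, so it is a $p$-th power. Admissibility follows because $\mathcal X\cap U_{s_0}=\{0\}$.
\end{proof}

\begin{lemma}\label{l:propagate}
Every $b$-admissible $u$ satisfies $s(u)=b$.
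\end{lemma}

\begin{proof}
Suppose $\tau=s(u)>b$, and let $\kappa$ exceed the left derivative of $V_u$ at $\tau$. We will find $b_1$ and a $b_1$-admissible $u_1$ with
\begin{equation}\label{e:gain}
s(u_1)\ge\tau+(1-1/p)/\kappa>b_1,
\end{equation}
such that $\kappa$ exceeds the left derivative of $V_{u_1}$ at $s(u_1)$. Iterating this contradicts $s(\cdot)\le s_0$.

The functions $t^{-N}(\phi\circ f^N-\phi)=t^{-N}\partial[u]_N/[u]_N$ are analytic on $U_b$, with rate at least $-1$. By \eqref{e:Taylor}, their successive differences have rate at least $\eta$ for $s>\tau$. By concavity, their limit $\partial\phi$ converges on a disc larger than $U_\tau$. Jacobson's formula for the $p$-th power of $\partial+\phi=u^{-1}\partial u$ gives $\phi-\phi^p=\partial^{p-1}\phi$. So $\phi-\phi^p$ also converges on a larger disc.

Write $\phi=\sum\phi_iz^i$ and $o_i=v(\phi_i)/i+\tau$. For some $\epsilon>0$ and all large $i$, we conclude that $\min(o_{pi},\epsilon)=\min(o_i,\epsilon)$, and that $o_i\ge\epsilon$ if $p\nmid i$. Since $\phi$ converges on $U_\tau$, one of the following two cases occurs. In both we use
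\[
p\,v_s([u_1]_N-1)=v_s([u]_N-[u_0]_N).
\]

\step{Case I:} $\phi$ converges on $U_{b_1}$ for some $b_1\in[b,\tau)$. Apply Lemma~\ref{l:peel} on $U_{b_1}$. By \eqref{e:Taylor}, $V_{u_0}=1$. So $V_{u_1}=V_u/p$ on $(b_1,\tau)$, and concavity gives the claim.

\step{Case II:} there is $i_0$ such that $o_i=0$ for all $i\in i_0p^{\mathbb N}$. Apply Lemma~\ref{l:peel} with $b_1=\tau$. Then $V_{u_1}\ge1/p$. Choose $\kappa_0<\kappa_1<\kappa$ and $\tau'<\tau$ with $V_u(\tau')\ge1-\kappa_0(\tau-\tau')$. For each large $N$, choose $i\in i_0p^{\mathbb N}$ with $\kappa_1N\le i<p\kappa_1N$.

We compare the values of $v_\tau$ on terms of degree $i$. For $t^N\phi$ the value is $N$. For $[u]_N$ it is at least
\[
v_{\tau'}([u]_N-1)+i(\tau-\tau')\ge N+(\kappa_1-\kappa_0)(\tau-\tau')N-o(N).
\]
For $[u_0]_N-1-t^N\phi$ it exceeds $N$, by \eqref{e:Taylor} at some $s$ close to $\tau$. Hence $v_s([u]_N-[u_0]_N)\le N+i(s-\tau)$ for $s>\tau$. So $1/p\le V_{u_1}(s)\le1/p+\kappa_1(s-\tau)$, and concavity again gives the claim.
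\end{proof}

\begin{proof}[Proof of Criterion $\bigstar$]
The series $h/z$ is $a$-admissible. Applying Lemmas~\ref{l:propagate} and~\ref{l:peel} repeatedly, we get
\[
h=z\,\varepsilon(z)\prod_{x\in\mathcal X\setminus\{0\}}(1-z/x)^{\alpha_x}.
\]
Here $\varepsilon$ is a unit on $U_a$, since units with constant term $1$ are closed in the $z$-adic topology. The exponents $\alpha_x\in\ZZ_p$ are constant along cycles. They are units, because $h'/h=1/X$ has a pole at $x$.

Put $\alpha_0=1$. If $f^N$ fixes $\mathcal X$ pointwise, we have on $U_a$
\begin{equation}\label{e:product}
1+t^N=\frac{\varepsilon\circ f^N}{\varepsilon}\prod_{x\in\mathcal X}\Big(\frac{f^N(z)-x}{z-x}\Big)^{\alpha_x}.
\end{equation}
At $x\in\mathcal X$ this gives $(f^N)'(x)=\lambda^{N/\alpha_x}$. At a fixed point of $f^N$ outside $\mathcal X$ it would give $t=0$. Since $p$-th roots are unique, all multipliers in $U_a$ have the stated form.

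Expanding \eqref{e:product} in $\Phi_N$ gives $t^N=\Phi_N/X+O(\Phi_N^2)$ for $v_s$, when $s>a$. So the differences $\Phi_{pN}/t^{pN}-\Phi_N/t^N$ have rate at least $1$ for $s>a$. They have rate at least $-p$ for $s=0$. By concavity, $\mathrm H(pa/(p+1))$ holds. As $a$ may be taken arbitrarily close to $a'$, we can make $a$ arbitrarily small.
\end{proof}

\section{Proof of the rigidity property}\label{s:rigid}

We assume the hypotheses of Proposition~\ref{p:rigid}, and suppose that $f$ is not exceptional. The contradiction is reached in \S\ref{s:variance}, assuming a ``counting'' property that is proved in \S\ref{s:count}.

\subsection{Periodic points in the unit disc}

By (M2), the zeros of $\Phi_N$ in $U_0$ are simple, so they lie in $\Per$. Let $P_N$ be the set of nonzero points of exact period $N$ in $U_0$. Newton polygons give $\sum_{P_1}v(x)=1$, and $\sum_{P_N}v(x)=N-N/p$ for $N>1$; compare \cite{LRL16}. So for $N>1$ the \emph{weights}
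\[
\omega(x)=v(x)/(N-N/p)
\]
form an $f$-invariant probability measure on $P_N$. We write $\lambda_x=(f^N)'(x)$.

\begin{lemma}\label{l:rate}
For $N>1$ and $x\in P_N$, we have $v(x)\le\min(1,C/N)$ and $v(f^{N/p}(x)-x)\ge N^2v(x)/C$.
\end{lemma}

\begin{proof}
Let $s_N=\max_{P_N}v$, attained at $x$, and write $N=p^n$. Put
\[
\beta_j=v_{s_N}(\Phi_{p^j}/z)=\sum_{i\le j}\ \sum_{y\in P_{p^i}}\min(s_N,v(y)).
\]
We have $v(\lambda_x-1)=\sum v(x-y)$, summed over the zeros $y\ne x$ of $\Phi_N$ in $U_0$. Each term is at least $\min(s_N,v(y))$. If $y=f^m(x)$ and $p^j\mid m$, it is at least $s_N+\beta_j$. So (M2) gives
\[
N\ge\beta_n+\sum_{j<n}(p-1)p^{n-1-j}\beta_j=\sum_{i\le n}p^{n-i}\sum_{y\in P_{p^i}}\min(s_N,v(y)).
\]
The right side exceeds $N(1-1/p)\sum_{i\le n}\min(1,s_N/s_{p^i})$. Hence $1/s_N\ge(p-1)\sum_{i<n}1/s_{p^i}$, and the first claim follows by induction. For any $x\in P_N$ we then have
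\[
v(\Phi_{N/p}(x))\ge\sum_{y\in P_{N/p}}\min(v(x),v(y))\ge\frac{v(x)}{s_{N/p}}\sum_{y\in P_{N/p}}v(y).\qedhere
\]
\end{proof}

Since $v(x)\le1$, every nonzero $\varphi\in\cO[\![z]\!]$ satisfies
\begin{equation}\label{e:Jensen}
\sum_{N>1}N\,\omega(\{x\in P_N:\varphi(x)=0\})\le2v_1(\varphi).
\end{equation}

\subsection{Galois orbits and critical points}

We enlarge $F$ and rescale $z$ so that $f$ is monic. The symbols $v$, $v_1$ and $U_0$, and power series at $v$, still refer to the old coordinate. We choose $S$ to contain $v$, and so that $a$ and the group in (M1) consist of $S$-units. Thus $|\sigma\lambda_x|_w$ is independent of $\sigma$, and equals $1$ for $w\notin S$.

Put $c_0=1/60$. We call $x\in P_N$ \emph{good} if its Galois orbit $O$ satisfies
\begin{equation}\label{e:good}
\omega(O\cap P_N)\le|O|\,N^{-3-c_0}.
\end{equation}
The product of the points of $O\cap P_N$ lies in $F_v$, so $\omega(O\cap P_N)\ge1/(CN)$. Hence a good point has at least $N^{2+c_0}/C$ conjugates.

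\begin{lemma}\label{l:good}
The good points of $P_N$ have total weight $1-o(1)$.
\end{lemma}

\begin{proof}
Choose $\ell$ with $d^\ell\asymp N^{1/50}$, and take $H$ from Lemma~\ref{l:uniform}. Remove its factors $x-y$, which does not change its height, and scale it to have Gauss norm $1$ at $v$. The product formula gives $v_1(H(z,z))\le CN^{9/10}$. Since $v_1(\Phi_{N/p})>N/p$, the same bound holds for $H(z,f^{N/p}(z))$. By \eqref{e:Jensen}, the pair $(x,y)=(x,f^{N/p}(x))$ is $\ell$-uniform for all $x$ outside a set of weight $O(N^{-1/10})$.

For such a pair and $w\in S$,
\[
\EE\log\max(|\sigma x-\sigma y|,r_\ell(\sigma x))\le g_\ell+C\ell d^{-2\ell}\le Cd^{-\ell}.
\]
Apply the product formula to $x-y$. As $U_0$ lies in a disc of level $\ell$ at $v$, we obtain
\[
\frac1{|O|}\sum_{x'\in O\cap P_N}v(f^{N/p}(x')-x')\le CN^{-1/50}.
\]
By Lemma~\ref{l:rate}, this implies \eqref{e:good} for large $N$.
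\end{proof}

\begin{lemma}\label{l:PCF}
The critical points of $f$ are preperiodic, and $L_w=\log|a|_w$. If $w\in S$, and $y\in\Per$ is non-critical and has $M$ conjugates, then
\begin{equation}\label{e:tail}
|\EE\psi(\sigma y)|\le\frac{C\log2M}{\sqrt M},\qquad
0\le\EE(\psi_n-\psi)(\sigma y)\le Cd^{-n}+C\frac{n+\log2M}{\sqrt M}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in P_N$ be good. We have $|\lambda_x|_w\le e^{CN}$ on $S$, so $|\lambda_x|_w\ge e^{-CN}$ by the product formula. Hence the conjugates of the cycle stay at distance at least $e^{-CN}$ from the critical points. Now \eqref{e:1D} with $r=e^{-CN}$ gives
\[
\frac1N\log|\lambda_x|_w\longrightarrow\log|a|_w+\sum_cG_w(c)=L_w .
\]
Summing over $w$ shows that every critical point has canonical height $0$. As $\lambda$ is non-constant, $f$ is not isotrivial. For such polynomials, points of canonical height $0$ are preperiodic \cite{Ben05}.

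Next, \eqref{e:1D} with $r=(2M)^{-C}$ bounds $\EE\log|\sigma y-c|_w$ from above by $C\log(2M)/\sqrt M$ at every $w\in S$. The product formula gives the lower bound. The last inequality follows from \eqref{e:1D} with $r=r_n(c)$.
\end{proof}

\subsection{Choice of a place}

The \emph{exponent} at $w$ of a point $\xi$ of period $j$ is $\chi(\xi)=j^{-1}\log|(f^j)'(\xi)|_w$. Let $\Xi_w$ be the set of exponents of the repelling periodic points that are not post-critical.

\begin{lemma}\label{l:place}
There is an expanding place $w\in S$ for which one of the following holds.
\begin{itemize}
\item[(I)] $L_w>0$, and $\Xi_w$ has an accumulation point in $(0,\infty)$.
\item[(II)] $L_{w'}=0$ for every place $w'$, and $\Xi_w\neq\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cL$ be the operator of averaging over preimages. Then
\begin{equation}\label{e:transfer}
\cL^i\psi(z)=d^{-i}\sum_c\log|z-f^i(c)|.
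\end{equation}
So $u=\sum_{i\ge1}\cL^i\psi$ is the logarithmic potential of an effective divisor $E$ supported on the post-critical set. The function $\psi^*=\psi+u-u\circ f$ is the potential of $E^*=\dv f'+E-f^*E$, and $\cL\psi^*=0$. Along any cycle outside the critical and post-critical sets, $\psi^*$ and $\psi$ have the same sum.

\step{Case I:} $a\notin k$. Then $p\mid d$, and $E^*\ne0$ by Lemma~\ref{l:exc}. Choose $w$ with $L>0$.

We claim that $\psi^*$ is not identically $0$ on the Julia set $J=\operatorname{supp}\mu$. This is clear if $J$ meets the support of $E^*$. Otherwise that support contains a preperiodic point outside $J$. The periodic point $z$ in its orbit gives a periodic closed disc $\bigcap_jD_j(z)$ of positive radius. The boundary point of this disc lies in $J$, and the derivative of the return map has absolute value at most $1$ there. So $\psi^*$ has negative sum along the cycle of that boundary point. This proves the claim.

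Suppose that (I) fails. The exponents of good points tend to $L$, so some repelling $\xi$ that is not post-critical has exponent exactly $L$. Let $j$ be its period. Let $B\ni\xi$ be a small disc, free of post-critical points, which the local inverse of $f^j$ contracts.

Suppose that $z\in B$ and $f^i(z)=\xi$. Compose the inverse branch of $f^i$ sending $\xi$ to $z$ with $n$ copies of this contraction. For large $n$ we get a fixed point of $f^{i+nj}$ in $B$ whose multiplier has absolute value $|(f^i)'(z)|e^{njL}$. Since (I) fails, $|(f^i)'(z)|=e^{iL}$. A fixed iterate of $B$ covers $K$, so $|(f^i)'(z)|\ge e^{iL-C}$ for all $i$ and all $z\in f^{-i}(\xi)$.

Let $\xi=z_0,z_1,\dots$ be a random backward orbit. The martingale $\sum_{s=1}^i\psi^*(z_s)$ is then at least $u(z_i)-C$. Moreover $\EE|u(z_i)|$ is bounded, since $u$ is bounded above on $K$ and $\cL^iu(\xi)\to0$. So the martingale converges, and $\psi^*(z_i)\to0$ almost surely. The law of $z_i$ tends to $\mu$, which contradicts the claim.

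\step{Case II:} $a\in k$. Then $L$ vanishes at every place. Take $x\in P_N$ that is not post-critical. By (M2), $\lambda_x$ is non-constant, so $x$ is repelling at some $w\in S$. Then $\psi^*$ has positive sum along its cycle, so $\int(\psi^*)^2d\mu>0$.

The functions $\psi^*\circ f^i$ are stationary ergodic reversed martingale differences. By the central limit theorem \cite{Bil61}, $j^{-1/2}\log|(f^j)'|$ has a non-degenerate normal limit law. So $\rho_j\ge\log|(f^j)'|$ is not bounded almost everywhere, and $w$ is expanding.
\end{proof}

We fix this place $w$. In both cases there is a repelling periodic point $\xi_0$, not post-critical, with $\chi(\xi_0)\neq L$. We enlarge $F$ so that $\xi_0\in F$. All the preceding lemmas apply to the new field.

\begin{proposition}[Counting property]\label{p:count}
Let $0<\eta<1/10$. Let $n$ be large, $\delta=d^n$ and $\ell=\lfloor\eta n/100\rfloor$. Let $H\in F[x,y]$ be nonzero of degree less than $\delta$. Then at most $\delta^{2+\eta}$ pairs $(x,y)\in\Per^2$ satisfy all of the following.
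\begin{itemize}
\item[(a)] $\fh_n(H;x,y)<0$, and $(x,y)$ lies on no horizontal or vertical line contained in $\{H=0\}$.
\item[(b)] Both $x$ and $y$ have at least $\delta$ conjugates.
\item[(c)] The pair $(f^i(x),f^j(y))$ is $2\ell$-uniform for all $0\le i,j\le5n$.
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition~\ref{p:rigid} assuming Proposition~\ref{p:count}}\label{s:variance}

Let $A=D_{\ell_0}(\xi_0)$, and put
\[
\Sigma=\sum_{j\ge0}\int_A\psi\circ f^j\,d\mu+\sum_{j\ge1}\int_A\cL^j\psi\,d\mu .
\]
In the first sum, the terms with $j\ge\ell_0$ vanish. The terms with $j\le\ell_0-C$ equal $\mu(A)\psi(f^j\xi_0)$, and the others are $O(\mu(A))$. The second sum is $O(\mu(A))$ by \eqref{e:transfer}. So $\Sigma/\mu(A)=\ell_0(\chi(\xi_0)-L)+O(1)$. We fix $\ell_0$ with $\Sigma\ne0$, and we will prove that $\Sigma=0$.

For good $x\in P_N$ and $m\in\ZZ/N\ZZ$, put
\[
c(x,m)=\EE\big[1_A(\sigma x)\,\psi(\sigma f^m(x))\big].
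\]
These numbers are bounded, by \eqref{e:tail}. The sum $\sum_m\psi(\sigma f^m(x))=\log|\lambda_x|_w-NL$ does not depend on $\sigma$. By \eqref{e:tail} again, its expectation is $O(N^{-c_0/2}\log N)$. Therefore
\begin{equation}\label{e:zero}
\sum_mc(x,m)=o(1).
\end{equation}

\step{Step I: small terms are negligible.}
Put $\eta=c_0/20$ and $\epsilon_n=n^3d^{-n/2}$. Give the pair $(x,m)$ the weight $\omega(x)$. Let $H_n$ and $H_n'$ be the polynomials of Lemma~\ref{l:sharp} for $A$ and for the union of the other discs of level $\ell_0$.

Let $n$ be large, with $\delta=d^n\le N^{2+c_0/2}$. Suppose that $|c(x,m)|\ge\epsilon_n$, and put $y=f^m(x)$. By \eqref{e:tail}, one of $\EE[1_A(\sigma x)\psi_n(\sigma y)]$ and $\EE[(1-1_A(\sigma x))\psi_n(\sigma y)]$ is at most $-\epsilon_n/2$. So $\fh_n$ is negative at $(x,y)$ for $H_n$ or for $H_n'$. Condition (b) of Proposition~\ref{p:count} holds as well.

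A curve of degree $D$ contains pairs $(x,f^m(x))$ of total weight at most $CD$. Indeed, a vertical line contributes at most $N\cdot CN^{-2}$, and off its vertical lines the curve has at most $D$ points above each $x$. By Lemma~\ref{l:uniform} and the invariance of $\omega$, the pairs violating (c) have weight at most $Cn^2d^{30\ell}\le C\delta^\eta$.

By Proposition~\ref{p:count}, the remaining pairs and all their conjugates number at most $2\delta^{2+\eta}+4\delta N$, where the second term accounts for lines. So by \eqref{e:good}, the pairs with $|c(x,m)|\ge\epsilon_n$ have total weight
\[
W_n\le C\delta^\eta+2\delta^{2+\eta}N^{-3-c_0}.
\]
For the largest permitted $n$ we have $N\epsilon_n\to0$. Also, $(2+c_0/2)(3/2+\eta)<3+c_0$. Summing $\epsilon_{n-1}W_n$ over $n>n_1$, we get, for each fixed large $n_1$,
\begin{equation}\label{e:small}
\sum_{x\text{ good}}\omega(x)\sum_{m:\,|c(x,m)|<\epsilon_{n_1}}|c(x,m)|\le Cd^{-n_1/4}+o(1).
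\end{equation}

\step{Step II: large terms come from algebraic iterates.}
For $\alpha\in\ZZ_p$, the iterate $f^\alpha$ is a power series with integral coefficients in $F_v$. It depends continuously and injectively on $\alpha$. Let $\Gamma$ be the set of $\alpha$ for which $f^\alpha$ is algebraic over $F(z)$. This is a union of cosets of $\ZZ$, and it contains $\ZZ$.

The pairs omitted from \eqref{e:small} are zeros of $H=H_{n_1}H'_{n_1}$. Up to a scalar, we can write
\[
H(z,y)=H^*(z,y)\prod_{\alpha\in\Gamma_1}(y-f^\alpha(z))^{n_\alpha}
\]
in $\cO[\![z]\!][y]$, where $\Gamma_1\subset\Gamma$ is finite and $H^*(z,f^\alpha(z))\ne0$ for all $\alpha\in\ZZ_p$. By compactness, $v_1(H^*(z,f^\alpha(z)))$ is bounded. The pairs at which $H^*$ vanishes have weight at most
\[
\int_{\ZZ_p}N\,\omega(\{x\in P_N:H^*(x,f^\alpha(x))=0\})\,d\alpha .
\]
This tends to $0$, by \eqref{e:Jensen} and dominated convergence. So \eqref{e:small} also holds with the inner sum taken over all $m\notin\Gamma_1\bmod N$.

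Let $c(\alpha)$ be the limit of $\sum_{x\text{ good}}\omega(x)c(x,\alpha\bmod N)$ along a fixed non-principal ultrafilter. Letting $n_1\to\infty$ and using \eqref{e:zero}, we find
\begin{equation}\label{e:sum}
\sum_{\alpha\in\Gamma}|c(\alpha)|<\infty,\qquad\sum_{\alpha\in\Gamma}c(\alpha)=0 .
\end{equation}

\step{Step III: each coset contributes $\Sigma$.}
Let $\alpha\in\Gamma$, and let $Q\in F[x,y]$ be irreducible with $Q(z,f^\alpha(z))=0$. As $F_v(\!(z)\!)$ is separable over $F(z)$, we have $(f^\alpha)'=-Q_x/Q_y$. The curve $Q=0$ is invariant under $f\times f$.

On its Berkovich space at $w$, take the limit $\nu$ of the laws of $(\sigma x,\sigma f^\alpha(x))$, where $x$ has law $\omega$. The measure $\nu$ is invariant, and both its marginals equal $\mu$ by \eqref{e:1D}. Let $(x_j,y_j)_{j\in\ZZ}$ be the associated stationary process. The truncation estimate \eqref{e:tail} lets us pass to the limit:
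\[
c(\alpha+j)=\EE[1_A(x_0)\psi(y_j)],\qquad c(j)=\EE[1_A(x_0)\psi(x_j)].
\]
In particular $\sum_{j\in\ZZ}c(j)=\Sigma$.

The function $\tau=\log|Q_x/Q_y|$ is $\nu$-integrable, because $Q_x/Q_y$ is a nonzero algebraic function of $x$. The chain rule gives $\psi(y_j)-\psi(x_j)=\tau_{j+1}-\tau_j$, where $\tau_j=\tau(x_j,y_j)$. Hence $c(\alpha+j)-c(j)=T_{j+1}-T_j$, with $T_j=\EE[1_A(x_{-j})\tau_0]$. By \eqref{e:sum}, $T_j$ has limits as $j\to\pm\infty$. They are equal, since forward and backward ergodic averages have the same limit. So $\sum_jc(\alpha+j)=\Sigma$.

Now \eqref{e:sum} forces $\Sigma=0$, a contradiction.\qed

\section{Proof of the counting property}\label{s:count}

A curve with too many periodic points must nearly preserve $\mu$ at scales where it is a union of discs. We show that this forces unusual expansion along the orbit of $x$ to be matched along the orbit of $y$, which (c) forbids.

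Suppose that Proposition~\ref{p:count} fails for arbitrarily large $n$. All asymptotic notation refers to $n\to\infty$.

\subsection{Reduction to one curve}

Some factor $Q$ of $H$, irreducible over $\overline F$ and with partial degrees adding up to $\delta_0$, vanishes at $\delta_0\delta^{1+\eta}/2$ or more of the pairs. Put $\Delta=\delta_0\delta$, and let $Z$ be the smooth projective model of $Q=0$. By (a), $x$ and $y$ are non-constant on $Z$. The hypotheses are symmetric, so we may assume $Q_y\ne0$.

Write $Q=Q_1(x^q,y)$, with $q$ the largest possible power of $p$. Put $Q^*=(\partial_1Q_1)(x^q,y)$. Discard the $O(\Delta)$ points at which $Q_y$, $Q^*$ or another factor of $H$ vanishes. We keep a set $T\subset Z$ of $M\asymp\Delta\delta^\eta$ pairs. Additivity gives $\fh_n(Q;P)<0$ on $T$.

Probabilities now refer to a random $\sigma$ and a uniformly random $P=(x,y)\in T$, and we suppress $\sigma$. At any place, let $\|Q\|$ be the supremum of $|Q|$ on $D_n(x)\times D_n(y)$, and put
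\[
b_1=\log\frac{\|Q\|}{|Q_y(P)|\,r_n(y)},\qquad b_2=\frac1q\log\frac{\|Q\|}{|Q^*(P)|\,r_n(x)^q}.
\]
These numbers are non-negative. Jensen's formula gives
\begin{equation}\label{e:roots}
\sum_{y'\neq y,\ Q(x,y')=0}\log^+\frac{r_n(y)}{|y-y'|}\le b_1,\qquad
\sum_{x'\neq x,\ Q(x',y)=0}\log^+\frac{r_n(x)}{|x-x'|}\le b_2,
\end{equation}
where roots are counted without multiplicity.

Cut the orbits of $x$ and $y$ into blocks of length $\lfloor\sqrt n\rfloor$. By \eqref{e:subadd}, (c) and Lemma~\ref{l:Kingman}, the means of $\rho_n(x)$ and $\rho_n(y)$ at $w'\in S$ are at most $(L_{w'}^++o(1))n$. Put $\Lambda_0=\sum_{w'}L_{w'}^+$. The product formula and $\fh_n(Q;P)<0$ give
\begin{equation}\label{e:budget}
\sum_{w'}\EE(b_1+b_2)\le(2\Lambda_0+o(1))n .
\end{equation}

By Hensel's lemma, over the open disc of radius $e^{-2b_1}r_n(x)$ about $x$, the curve has a branch through $P$ with values in $D_n(y)$. Above $S$, shrink this radius by a factor $\delta^{-C}$, so that $G\circ x$ and $G\circ y$ are at most $\delta^{-10}$ on the branch. Lemma~\ref{l:Hodge} applies to these discs $B_P$, with $\Lambda\le Cn$.

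From now on we work at $w$. For $\nu\in\{\nu_x,\nu_y\}$ and $\varphi$ as in that lemma, we have
\begin{equation}\label{e:H}
\Big|\EE\varphi(P)-\EE\int\varphi\,d\nu\Big|^2\le\frac{Cn}{M}\,\EE\,\cE(\varphi).
\end{equation}

Let $j$ be the least integer with $d^j\deg x\ge\Delta\delta^{\eta/2}$, and put $j_1=\lfloor(1+\eta/4)n\rfloor$. Then $j_1\le j\le3n$. A \emph{cell of level $i$} is a component of $x^{-1}(\cD_i)$ in $Z$. For a union $W$ of cells of level $i\le j+\ell$, consider
\[
\varphi=1_W\cdot\big(1-\max\{G\circ x/g_i,\ \delta^{-1}\}\big).
\]
Its energy is at most $\deg x/g_i\le CM\delta^{-\eta/2}d^\ell$. So \eqref{e:H} gives the following.

\begin{lemma}\label{l:TV}
On the cells of any level $i\le j+\ell$, the uniform measure on $T$ and the measures $\nu_x,\nu_y$ differ by $O(\delta^{-\eta/5})$ in expected total variation.
\end{lemma}

\subsection{Typical orbits}

Let $\xi$ be any fixed repelling periodic point that is not post-critical, with exponent $\chi$. Let $\mathcal A$ be the event $f^j(x)\in D_\ell(\xi)$. Its probability is at least $\delta^{-\eta/100}/2$, which is much larger than the error in Lemma~\ref{l:TV}.

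\begin{lemma}\label{l:typical}
In probability, uniformly for $s\le4n$,
\begin{equation}\label{e:typ}
\rho_s=Ls+o(n),\qquad\log m_s=o(n)
\end{equation}
at both $x$ and $y$. Conditionally on $\mathcal A$, the same holds at $y$, while uniformly for $i\le\ell$,
\begin{equation}\label{e:atyp}
\rho_{j+i}(x)-\rho_j(x)=\chi i+o(n),\qquad\log m_{j+i}(x)=o(n).
\end{equation}
\end{lemma}

\begin{proof}
By (c), conditionally on $\mathcal A$, the law of each $f^i(y)$ on the discs of level $2\ell$ is $\mu$ up to a factor $1+O(d^{-4\ell})$. Cutting into blocks as above gives $\EE(\rho_s(y)-Ls)^+=o(n)$ and $\EE\log m_s(y)=o(n)$ for the conditional expectations.

The conditional mean of $\psi_{2\ell}(f^i(y))$ is $o(1)$. By (b) and \eqref{e:tail}, that of $(\psi_{2\ell}-\psi)(f^i(y))$ is at most $Cd^\ell(d^{-2\ell}+n/\sqrt\delta)=o(1)$. Since $\rho_s\ge\log|(f^s)'|$, we get $\EE\rho_s(y)\ge Ls-o(n)$. This proves \eqref{e:typ} for each $s$. Uniformity follows because $\rho_s$ and $m_sd^{-s}$ are monotone in $s$. The unconditional statements are proved in the same way.

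By Lemma~\ref{l:TV}, it is enough to prove \eqref{e:atyp} when $x$ has law $\mu$. Then $D_j(x)$ is independent of $\mathcal A$. By \eqref{e:transfer}, the conditional mean of $\log|(f^j)'(x)|$ is $Lj+O(1)$. So the non-negative quantity $\rho_j-\log|(f^j)'|$ has conditional mean $o(n)$. Now apply \eqref{e:subadd}, using $\rho_i(\xi)=\chi i+O(1)$ and $m_i(\xi)=O(1)$.
\end{proof}

We call $P$ \emph{ordinary} if $b_1+b_2\le(20\Lambda_0+o(1))n$ and \eqref{e:typ} holds at $x$ and at $y$. By \eqref{e:budget}, the error terms can be fixed, independently of $\xi$, so that this has probability at least $4/5$. For ordinary $P$, \eqref{e:modulus} gives
\begin{equation}\label{e:gap}
\rho_{j_1}-\rho_n\ge\delta^{-o(1)}\quad\text{at $x$ and at $y$}.
\end{equation}
In case (I) the lower bound improves to $\eta Ln/5$.

\subsection{Most cells are discs}

A cell $B$ of level $j$ is \emph{regular} if it is a closed disc, contains an ordinary point, contains no zero of $Q_yQ^*$, and is mapped by $y$ into a disc of level $j_1$. Then $b_1$, $b_2$, $D_j(x)$ and $D_{j_1}(y)$ are constant on $B$.

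\begin{lemma}\label{l:regular}
With probability at least $3/4$, the point $P$ lies in a regular cell.
\end{lemma}

\begin{proof}
A \emph{piece} is a component of $x^{-1}(\cD_j)\cap y^{-1}(\cD_{j_1})$. We first show that a piece $W$ containing an ordinary point $P=(x,y)$ satisfies
\begin{equation}\label{e:mass}
\nu_x(W)\le\delta^{o(1)}/(d^j\deg x).
\end{equation}
For $x'\in D_j(x)$, let $e(x')$ be the number of zeros of $Q(x',\cdot)$ in $D_{j_1}(y)$. The Newton polygon gives
\[
(e(x')-1)(\rho_{j_1}(y)-\rho_n(y))\le b_1+\log|Q_y(x,y)/Q_y(x',y)| .
\]
By Jensen's formula and \eqref{e:gap}, $Q_y(\cdot,y)$ has at most $\delta^{o(1)}$ zeros $z$ in $D_j(x)$. Each contributes at most $\log(r_j(x)/|x'-z|)$ to the last term. The $\mu$-average of this over $D_j(x)$ is at most $g_j/\mu(D_j(x))\le\log R$. So the average of $e(x')$ is at most $\delta^{o(1)}$. Since $m_j(x)=\delta^{o(1)}$, this proves \eqref{e:mass}.

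At most $d^{j_1}\deg y\le\Delta\delta^{\eta/4}$ pieces contain a point that $y$ maps to the boundary of $\cD_{j_1}$. All other pieces are cells. At most $O(\Delta)$ cells contain a zero of $Q_yQ^*$. A cell that is not a disc has positive genus or at least two ends. The complement of the union of the cells has at most $\deg x$ components, since each contains a pole of $x$. Hence at most $\operatorname{genus}(Z)+\deg x=O(\Delta)$ cells are not discs.

Let $W$ now be the union of the pieces that contain an ordinary point and are not regular cells. We have shown that $\nu_x(W)\le\delta^{-\eta/4+o(1)}$. Applying \eqref{e:H} to
\[
1_W\cdot\big(1-\max\{G\circ x/g_j,\ G\circ y/g_{j_1},\ \delta^{-1}\}\big)
\]
gives $\Prob(P\in W)=o(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:count}}

Under $\nu_x$, the point $f^j(x)$ has law $\mu$ on each cell of level $j$. So by Lemmas~\ref{l:TV} and~\ref{l:regular}, $P$ lies in a regular cell with conditional probability at least $1/2$ given $\mathcal A$.

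Let $B_i$ be the cell of level $j+i$ containing $P$. By Lemma~\ref{l:TV}, outside an event of probability $O(\ell\delta^{-\eta/5})=o(\Prob(\mathcal A))$ we have
\begin{equation}\label{e:match}
1/2\le\nu_x(B_i)/\nu_y(B_i)\le2\qquad(0\le i\le\ell).
\end{equation}
So we can fix $\sigma$ and $P$ such that $B_0$ is regular, \eqref{e:atyp} and \eqref{e:match} hold, and \eqref{e:typ} holds at $y$. The $B_i$ are then nested discs.

On a subdisc of $B_0$ containing $P$, write $e_1$ and $qe_2$ for the degrees of $x$ and $y$. As $Q_yQ^*$ has no zero in $B_0$, the fibers through $P$ in this subdisc have $e_1$ and $e_2$ distinct points. By \eqref{e:roots} and \eqref{e:gap}, we have $e_1,e_2\le\delta^{o(1)}$. In case (I), we even have $e_1,e_2\le C_1$ for a constant $C_1$ independent of $\xi$. Now
\[
\nu_x(B_i)=\frac{e_1m_{j+i}(x)}{d^{j+i}\deg x},\qquad\nu_y(B_i)=\frac{qe_2\,\mu(y(B_i))}{\deg y}.
\]
Define $j'\in[n,3n]$ by $d^{j'}=qd^j\deg x/\deg y$. Then \eqref{e:match} gives $\mu(y(B_i))=d^{-j'-i+o(n)}$. By \eqref{e:typ}, the disc $y(B_i)$ lies between two discs $D_s(y)$ with $s=j'+i+o(n)$.

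Let $X$, $Y$ and $\varrho$ be minus the logarithms of the radii of $x(B)$, $y(B)$ and $B$, as the disc $B\ni P$ shrinks from $B_0$ to $B_\ell$. Then $dX=e_1\,d\varrho$ and $dY=qe_2\,d\varrho$, and the integers $e_1,e_2$ are non-increasing. We have shown that
\begin{equation}\label{e:slopes}
X(B_i)-X(B_0)=\chi i+o(n),\qquad Y(B_i)-Y(B_0)=Li+o(n).
\end{equation}

\step{Case (I).} The pair $(e_1,e_2)$ is constant on a range of $i$ of length at least $\ell/(3C_1)$. So $\chi/L=e_1/(qe_2)+o(1)$. The numbers $e_1/(p^se_2)$ with $e_1,e_2\le C_1$ and $s\ge0$ accumulate only at $0$. By Lemma~\ref{l:place}, we can choose $\xi$ so that $\chi/L$ is not one of them. This is a contradiction.

\step{Case (II).} Here $L=\Lambda_0=0$, so $b_1=o(n)$. By \eqref{e:slopes} and \eqref{e:roots},
\[
\chi\ell+o(n)=\int(dX-dY)\le\int(e_1-1)\,d\varrho\le\int(e_1-1)\,dY\le b_1 .
\]
This contradicts $\chi>0$.\qed

\section{Proof of Theorems~\ref{t:main} and~\ref{t:app}}\label{s:main}

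\subsection{Exceptional polynomials are linearizable}

Let $f=zQ^m$ be as in \eqref{e:exc}, and put $g(w)=wQ(w^m)$. Choose $w_0$ with $w_0^m=z_0$. As $g$ commutes with the $m$-th roots of unity, $w_0$ is fixed by some iterate $g^r$. The multiplier of $f^r$ at $z_0$ is $c^r$ or $c^{mr}$. So Theorem~\ref{t:Lindahl} linearizes $g^r$ at $w_0$.

If $z_0\ne0$, then $w\mapsto w^m$ is a local conjugacy. If $z_0=0$, the linearizing map $h$ of $g^r$ commutes with the $m$-th roots of unity, by uniqueness. Then $h(w)^m=h_1(w^m)$, and $h_1$ linearizes $f^r$.

\subsection{Linearizable polynomials are exceptional}

By Lemma~\ref{l:exc} we may pass to an iterate. So we assume that $z_0=0$ and that $f$ is normalized. Suppose that $f$ is linearizable and not exceptional. We specialize $f$ to a counterexample to Proposition~\ref{p:rigid}.

We use a theorem of Allouche, Mend\`es France and van der Poorten \cite{AMP88}. If $1,\beta_1,\dots,\beta_r\in\ZZ_p$ are linearly independent over $\mathbb Q$, then the series $\gamma_i=(1+t)^{\beta_i}$ are algebraically independent over $\FF_p(t)$. All multipliers of $f$ are algebraic over one finitely generated field. So the exponents $\beta$ given by Criterion~$\bigstar$, together with $1$, span a finite-dimensional $\mathbb Q$-vector space. Choose a basis $1,\beta_1,\dots,\beta_r$ of it in $\ZZ_p$.

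Choose a subfield $k\subset\cO$ mapping onto the residue field. The $\gamma_i$ remain algebraically independent over $k(t)$, because $k$ and $\FF_p(\!(t)\!)$ are linearly disjoint. Let $\mathcal R\subset\cO$ be the normalization of the $k$-algebra generated by the $\gamma_i$ and the coefficients of $f$. Exceptional polynomials of degree $d$ form a constructible set. So there is a nonzero $\theta\in\mathcal R$ such that every specialization of $f$ with $\theta\ne0$ has degree $d$ and is not exceptional.

There is a $k[t]$-homomorphism $\pi\colon\mathcal R\to\cO\cap\overline{k(t)}$ such that:
\begin{itemize}
\item $\pi$ is congruent to the inclusion modulo the maximal ideal of $\cO$;
\item $\pi(\theta)\neq0$;
\item the numbers $n_i=v(\pi(\gamma_i)/\gamma_i-1)$ are distinct integers, greater than $1$ and prime to $p$.
\end{itemize}
Indeed, the map $(\gamma_i)\colon\operatorname{Spec}\mathcal R\to\mathbb A^r_{k[t]}$ is generically flat. So it is open on $\cK$-points near the inclusion. This gives such a $\pi$ with values in $\cO$ and with $\pi(\gamma_i)\in\FF_p[t]$. Once these values are fixed, the requirements are finitely many algebraic and valuative conditions over $k(t)$. By the model completeness of algebraically closed valued fields \cite{Rob56}, they have a solution in $\overline{k(t)}$.

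The fraction field $F$ of $\pi(\mathcal R)$ is finite over $k(t)$, and $\pi(f)$ is normalized at $v$. It remains to check (M1) and (M2).

Let $\mathcal R^h$ be the henselization of $\mathcal R$ at the center of $v$. Both $\pi$ and the inclusion extend to $\mathcal R^h$. The second extension is injective, because $\mathcal R$ is normal. By Hensel's lemma, $f^N-z$ has a monic factor $W\in\mathcal R^h[z]$ whose roots, under either homomorphism, are the fixed points in $U_0$ of the $N$-th iterate. Choose $e\ge1$ such that at each root $x$ of $W$,
\[
((f^N)'(x))^e=\lambda^{eN\beta}=\lambda^{a_0}\prod_i\gamma_i^{a_i},\qquad a_i\in\ZZ,\quad\beta\in\ZZ_p^\times .
\]
These elements lie in $\mathcal R^h$. They are the roots of the characteristic polynomial of $((f^N)')^e$ on $\mathcal R^h[z]/(W)$. Applying $\pi$, we see that each corresponding multiplier $\lambda'$ of $\pi(f)^N$ satisfies
\[
(\lambda')^e=\lambda^{a_0}\prod_i\pi(\gamma_i)^{a_i}=\lambda^{eN\beta}\prod_i(\pi(\gamma_i)/\gamma_i)^{a_i}.
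\]
The first equality gives (M1).

On the non-trivial factors of the last product, $v(\cdot-1)$ takes the values $Np^{\ord_pe}$ and $n_ip^{\ord_pa_i}$. These are distinct. So $v((\lambda')^e-1)\le Np^{\ord_pe}$. Since $\lambda'\equiv1$ modulo the maximal ideal, this is (M2).

By Proposition~\ref{p:rigid}, $\pi(f)$ is exceptional. This contradicts $\pi(\theta)\ne0$ and completes the proof of Theorem~\ref{t:main}.\qed

\subsection{Proof of Theorem~\ref{t:app}}

Exceptional polynomials have degree divisible by $p$, so (1) follows from Theorem~\ref{t:main}. If $p\nmid d$, then $f'$ is never constant, and the conjecture follows from (1). If $d=p=2$, then $f'$ is always constant, and Theorem~\ref{t:Lindahl} applies. If $p\mid d$ and $d\ge3$, choose $c$ with $c^{d-1}=\lambda$. The polynomial $z(c+z)^{d-1}$ is exceptional, hence linearizable, and its derivative $c(c+z)^{d-2}$ is not constant.\qed

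\end{document}
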